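# Carlson's and Gowers' theorems in ACA₀⁺, and a new lower bound for Hindman's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Carlson's theorem for colorings of variable words, in every finite dimension, and Gowers' FIN$_k$ theorem in $\mathsf{ACA}_0^+$. The proofs use neither ultrafilters nor enveloping semigroups. We deduce that the versions for open colorings of infinite sequences are equivalent to $\mathsf{ATR}_0$. We also construct a computable instance of Hindman's theorem with no $\Sigma^0_4$ solution. It follows that computable full-matches, in the sense of Towsner, do not always exist.

## 1. Introduction

### The statements

A (located) *word* over a finite alphabet $\Sigma$ is a finite partial function $\mathbb N\to\Sigma$. Write $\min w$ and $\max w$ for the ends of its domain, with $\min\emptyset=\infty$ and $\max\emptyset=-1$. If $\max u<\min v$, write $u<v$ and $uv=u\cup v$. We consider three settings. Each has a notion of *variable word* and a finite monoid $\mathsf M$ of substitutions.

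* **(C)** $\Sigma=A\sqcup\{\star\}$ with $A\neq\emptyset$. A word is variable if it contains $\star$. The monoid consists of the identity and the maps $\sigma_a$ ($a\in A$) replacing $\star$ by $a$.
* **(G$_k$)** $\Sigma=\{1,\dots,k\}$. A word is variable if it contains $k$. The monoid is $\{T^0,\dots,T^k\}$, where $T$ erases each letter $1$ and lowers all other letters by one.
* **(H)** $\Sigma$ is arbitrary, every nonempty word is variable, and $\mathsf M=\{\mathrm{id}\}$.

A *block sequence* is a sequence $B=(b_0<b_1<\cdots)$ of variable words, infinite unless stated otherwise. Put
$$\langle B\rangle=\{\tau_1(b_{i_1})\cdots\tau_r(b_{i_r}) : r\ge0,\ i_1<\dots<i_r,\ \tau_j\in\mathsf M\}.$$
Let $V(B)$ be the set of variable words in $\langle B\rangle$; these are the products in which some $\tau_j$ is the identity. Let $W(B)=\langle B\rangle\setminus V(B)$, which contains the empty word. Write $B'\le B$ if all terms of $B'$ lie in $V(B)$.

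Consider the following statement.

> For every finite coloring of the block sequences of length $d$, there is a $B$ such that all block sequences of length $d$ with terms in $V(B)$ have the same color.

In setting (C), for all finite $A$, this is Carlson's theorem for variable words [4], denoted $\mathsf{CT}^d$. The non-located version follows by forgetting positions. In setting (G$_k$) it is Gowers' theorem [8], denoted $\mathsf{GT}^d_k$. The case $\mathsf{GT}^1_1$ is the finite unions form of Hindman's theorem $\mathsf{HT}$.

For $d\le\omega$, an *ordered $d$-variable word* is a string over $A\cup\{x_j:j<d\}$ in which every $x_j$ occurs, and all occurrences of $x_j$ precede those of $x_{j+1}$. It is finite if $d<\omega$. For an ordered $\omega$-variable word $\mathbf w$, the string $\mathbf w[u]$ is obtained by replacing each $x_i$ by $u(i)$ and, if $u$ is finite, cutting before the first $x_{|u|}$. The *Ordered Variable Word theorem* $\mathsf{OVW}^d$ says that for every finite coloring of the ordered $d$-variable words, there is a $\mathbf w$ such that the color of $\mathbf w[u]$ is the same for all ordered $d$-variable words $u$.

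### Previous results

Recall that $\mathsf{ACA}_0^+$ asserts the existence of $\omega$-jumps. Blass, Hirst and Simpson [2] proved that $\mathsf{ACA}_0^+$ implies $\mathsf{HT}$, and that $\mathsf{HT}$ implies $\mathsf{ACA}_0$.

Bompard, Liu and Patey [3] proved in $\mathsf{ACA}_0^+$ the weaker form of Carlson's theorem in which only constant words are colored. They asked for the strength of the theorem for variable words. Le Houérou and Patey [11] report that its only known proofs use ultrafilters or topological dynamics (enveloping semigroups [7]). They also report that the best upper bound even for $\mathsf{OVW}^1$ is $\Pi^1_1\text{-}\mathsf{CA}_0$, an unpublished result of Liu.

Kreuzer [10] showed that $\forall k\,\mathsf{GT}^1_k$ is not provable in $\mathsf{ACA}_0$ and asked for an upper bound. An ultrafilter-free proof of Gowers' theorem is proposed in [6]; I know of no reverse-mathematical analysis of it.

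There are computable instances of $\mathsf{HT}$ with no $\Delta^0_2$ solution [2], no $\Sigma^0_2$ solution [15], and no $\Pi^0_3$ solution. The last result, due to Liao [12], was the best known.

### New results

**Theorem A.** *For all standard $d,k\ge1$, $\mathsf{ACA}_0^+$ proves $\mathsf{CT}^d$, $\mathsf{OVW}^d$ and $\mathsf{GT}^d_k$. With $\Sigma^1_1$-induction added, it proves $\forall k\,\mathsf{GT}^1_k$.*

Each of these statements implies $\mathsf{HT}$. Lowering the bound $\mathsf{ACA}_0^+$ for any of them would therefore improve the 1987 bound for Hindman's theorem. For open colorings we obtain the exact strength.

**Theorem B.** *Over $\mathsf{RCA}_0$, each of the following is equivalent to $\mathsf{ATR}_0$.*

1. *In setting* (C), *or in* (G$_k$) *for a fixed $k$: for every open set $\mathcal O$ of block sequences there is a $B$ such that $\{B':B'\le B\}$ is contained in, or disjoint from, $\mathcal O$.*
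2. *For every open set $\mathcal O$ of ordered $\omega$-variable words there is a $\mathbf w$ such that the set of all $\mathbf w[\mathbf u]$, for ordered $\omega$-variable words $\mathbf u$, is contained in, or disjoint from, $\mathcal O$.*

Write $\mathrm{FS}(H)$ for the set of nonempty finite sums of distinct elements of $H$.

**Theorem C.** *There is a computable $f:\mathbb N\to2$ such that $\mathrm{FS}(H)$ is not monochromatic for any infinite $\Sigma^0_4$ set $H$.*

Towsner's proof of $\mathsf{HT}$ [15] iterates objects called *full-matches*, defined in §7. If computable colorings always had computable full-matches, they would have arithmetical solutions. Liu and Patey [13] call the existence of such full-matches an open question of central importance to the computable analysis of $\mathsf{HT}$. The answer is negative.

**Corollary D.** *Some computable finite coloring has no computable full-match.*

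We do not decide whether $\mathsf{ACA}_0$ proves $\mathsf{HT}$.

The upper bounds combine minimality and proximality, as in Furstenberg and Katznelson [7], with a form of Towsner's dichotomy "match, or lose a color". The new point is that failure to match is a closed condition that survives limits along non-variable words. An unmatched point can therefore be moved to one that is recurrent for all substitutions simultaneously.

## 2. Systems and limits

This section takes place in $\mathsf{ACA}_0$. An object is *canonical* if it is defined from the data by a fixed arithmetical formula. We make choices canonical by taking least witnesses and leftmost points of closed sets. In $\mathsf{ACA}_0^+$ a canonical construction can be iterated along $\mathbb N$, and the resulting sequence is computable from the $\omega$-jump of the data.

Two nonempty images of the same variable word under $\mathsf M$ have intersecting domains. So if $u<v$ lie in $\langle B\rangle$, the blocks used by $u$ precede those used by $v$. Writing $V=V(B)$ and $W=W(B)$, we get
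$$VV,\ VW,\ WV\subseteq V,\qquad WW\subseteq W,\qquad \sigma(\langle B\rangle)\subseteq W\ \ (\sigma\ne\mathrm{id}).$$
Also, $B'\le B$ implies $V(B')\subseteq V(B)$ and $W(B')\subseteq W(B)$.

A *system* is a copy $X$ of Cantor space with continuous maps $x\mapsto wx$, one for each word $w$, such that $\emptyset x=x$ and $(uv)x=u(vx)$. Finite products of systems are systems, and we allow the one-point empty product. For $\sigma\in\mathsf M$, let $X_\sigma$ be $X$ with $w$ acting as $\sigma(w)$. Write $x=_ny$ if $x$ and $y$ have the same first $n$ bits. The classes of $=_n$ are the *$n$-cells*.

For a set $S$ of words, define
$$x\to_S y\iff\forall n\ \exists w\in S\ (\min w>n\ \wedge\ wx=_ny),\qquad S[x]=\{y:x\to_Sy\}.$$
Our sets $S$ always contain words with arbitrarily large minimum. Hence $S[x]$ is nonempty and closed, with a canonical code. By compactness, $S[x]=\{y\}$ means that $wx\to y$ as $\min w\to\infty$ in $S$. The sets $V(B)[x]$ and $W(B)[x]$ do not change when finitely many terms of $B$ are deleted. Witnesses for $x\to_{V(B)}y$ can be taken to form a block sequence $\le B$.

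We use two facts repeatedly.

* **Composition.** If $x\to_{S'}y\to_Sz$, then $x\to_{SS'}z$. Indeed, choose $u\in S$ with $uy$ close to $z$, then $v>u$ in $S'$ with $vx$ sufficiently close to $y$. In particular, $V[x]$ is closed under both $\to_V$ and $\to_W$.
* **Extension.** If $x\to_Sy$ and $x'$ is a point of another system, then $(x,x')\to_S(y,y')$ for some $y'$. This follows from compactness.

Let $S$ be $V$ or $W$. Call $y$ *$S$-minimal* if $y\to_Sz$ implies $z\to_Sy$. In that case $y\in S[y]$, and every point of $S[y]$ is $S$-minimal. Consequently,
$$\text{if $y$ is $V$-minimal and $y\to_Wz$, then $z\in V[y]$ and $z$ is $V$-minimal.}\tag{1}$$

**Lemma 1.** *Let $S$ be $V(B)$ or $W(B)$.*

*(a) $S[x]$ contains a canonical $S$-minimal point.*

*(b) Suppose that $x\to_Sy$, that $y$ is $S$-minimal, and that $x'$ is a point of another system. There is a canonical $y'$ such that $(x,x')\to_S(y,y')$ and $(y,y')$ is $S$-minimal.*

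*Proof.* (a) We use the usual greedy construction; compare [5]. For a cell $U$ and $m\in\mathbb N$, put
$$P(U,m)=\{y:\forall w\in S\ (\min w>m\Rightarrow wy\notin U)\}.$$
These sets are closed, and closed under $\to_S$. Moreover, $y\to_Sz$ if and only if $y\notin P(U,m)$ for all $m$ and all cells $U\ni z$.

Start with $S[x]$, go through the sets $P(U,m)$ in order, and intersect with each one whenever the result is nonempty. These decisions are computable in the jump of the codes. The final intersection $L$ is nonempty and closed under $\to_S$, and all its points belong to exactly the same sets $P(U,m)$. Thus $S[y]$ is the same nonempty set $N\subseteq L$ for all $y\in L$. Every point of $N$ is minimal.

(b) By extension, $(x,x')\to_S(y,y_1)$ for some $y_1$. Take a minimal $(z,z_1)\in S[(y,y_1)]$. Since $y$ is minimal, $z\to_Sy$. Extend this to $(z,z_1)\to_S(y,y')$. ∎

Minimality of $y$ is an arithmetical property: it says that $S[y]\cap P(U,m)=\emptyset$ whenever $y\in U$.

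**Lemma 2.** *Let $B=(b_i)$ be a block sequence.*

*(a) If $\sigma(b_i)y\to y$ for all $\sigma\in\mathsf M$, then some subsequence $B'$ satisfies $\langle B'\rangle[y]=\{y\}$.*

*(b) If $b_ix\to y$, and $\sigma(b_i)x\to x$ for all $\sigma\neq\mathrm{id}$, then some subsequence $B'$ satisfies $V(B')[x]\subseteq\langle B'\rangle[y]$.*

*(c) In setting* (C), *if $\sigma_a(b_i)x\to y$ and $\sigma_a(b_i)y\to y$ for all $a$, then some subsequence $B'$ satisfies $W(B')[y]=\{y\}$ and $(W(B')\setminus\{\emptyset\})[x]=\{y\}$.*

*Proof.* Choose $n_0,b'_0,n_1,b'_1,\dots$ in this order. Take $b'_i$ so far out that each assumed limit is attained up to $=_{n_i}$. Then take $n_{i+1}>n_i$ so large that $z=_{n_{i+1}}z'$ implies $uz=_{n_i}uz'$ for all the finitely many words $u$ with $\max u\le\max b'_i$.

(a) We show that $uy=_{n_i}y$ for $u\in\langle b'_i,b'_{i+1},\dots\rangle$, by induction on the number of factors. If $u=\sigma(b'_j)v$ with $j\ge i$, then $vy=_{n_{j+1}}y$. Hence $uy=_{n_j}\sigma(b'_j)y=_{n_j}y$.

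(b) The same induction gives $vx=_{n_i}x$ for $v\in W(b'_i,b'_{i+1},\dots)$. Write $w\in V(B')$ as $ub'_jv$, with $u\in\langle B'\rangle$ and $v\in W(B')$. Then $b'_jvx=_{n_j}y$, so $wx=_{n_{j-1}}uy$ if $j\ge1$. Both $j$ and $\min u$ tend to infinity with $\min w$, which proves the inclusion.

(c) The same induction, starting from products with one factor, gives $ux=_{n_i}y$ and $uy=_{n_i}y$ for nonempty $u\in W(b'_i,b'_{i+1},\dots)$. ∎

The conclusion of (a) passes to subsequences, so (a) and (b) can be applied in succession.

## 3. The main construction

For $y\in X$, let $\Delta y$ be the constant tuple $(y)_{\sigma\in\mathsf M}$ in the system $\prod_{\sigma\in\mathsf M}X_\sigma$. Witnesses for $\Delta y\to_{V(B)}\Delta y$ satisfy the hypothesis of Lemma 2(a). In §4 we verify the following property in each setting.

> **(R)** For every $B$ and every $V(B)$-minimal point $y$, there is a canonical $y'$ such that $y\to_{W(B)}y'$ and $\Delta y'$ is $V(B)$-minimal.

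**Proposition 3** ($\mathsf{ACA}_0^+$). *Assume* (R). *If $W(B)[x]=\{x\}$, then there are $B'\le B$ and $y$ such that*
$$V(B')[x]=\{y\}\quad\text{and}\quad\langle B'\rangle[y]=\{y\}.$$
*They are canonical relative to the $\omega$-jump of the data.*

*Proof.* For $D\le B$ put $K(D)=V(D)[x]$, and note that $W(D)[x]=\{x\}$. Say that $y$ is *$n$-matched in $D$* if $wx=_nwy$ for some $w\in V(D)$.

We iterate a canonical operation on pairs $(D,n)$, starting with $(B,0)$. Given $(D,n)$, choose a $V(D)$-minimal point $m\in K(D)$, and put $N=V(D)[m]\subseteq K(D)$.

**Case 1: some point of $N$ is not $n$-matched in $D$.** These points form a closed set; let $y$ be the leftmost one. It is $V(D)$-minimal, so (R) gives a point $y'$. By (1), $y'\in N$.

The point $y'$ is not $n$-matched either. Suppose that $wx=_nwy'$ with $w\in V(D)$. There are words $u>w$ in $W(D)$ with $uy$ arbitrarily close to $y'$ and $ux$ arbitrarily close to $x$. For a suitable such $u$ we get $wux=_nwuy$. Since $wu\in V(D)$, this contradicts the choice of $y$.

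As $\Delta y'$ is minimal, Lemma 2(a) gives $D'\le D$ with $\langle D'\rangle[y']=\{y'\}$. For all $w\in V(D')$ with large minimum we have $wy'=_ny'$, and therefore $wx\neq_ny'$. Thus $K(D')\subseteq K(D)$ misses the $n$-cell of $y'$, which $K(D)$ meets. Pass to $(D',n)$.

**Case 2: every point of $N$ is $n$-matched in $D$.** By compactness, there is a nonempty finite initial segment $t_n$ of $D$ such that every point of $N$ is $n$-matched by a word in $V(t_n)$. Put $N_n=N$. Apply Lemma 2(b) to witnesses for $x\to_{V(D)}m$. This gives $D'\le D$, lying beyond $t_n$, with
$$K(D')\subseteq\langle D'\rangle[m]\subseteq N_n.$$
Pass to $(D',n+1)$.

The whole iteration exists by $\mathsf{ACA}_0^+$. There are only $2^n$ many $n$-cells, so Case 1 occurs at most $2^n$ times for each $n$. Hence every $t_n$ is defined. Let $E\le B$ be the concatenation of $t_0,t_1,\dots$. For each $D$ in the iteration, some tail of $E$ is $\le D$. Therefore $K(E)\subseteq N_n$ for all $n$.

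By Lemma 1(a) and (R), there is $y\in K(E)$ such that $\Delta y$ is $V(E)$-minimal. For each $n$ choose $w_n\in V(t_n)$ with $w_nx=_nw_ny$. Passing to a convergent subsequence gives
$$(x,\Delta y)\to_{V(E)}(z,\zeta),$$
where the identity coordinate of $\zeta$ is $z$. By minimality, $\zeta\to_{V(E)}\Delta y$, and the same witnesses take $z$ to $y$. By composition,
$$(x,\Delta y)\to_{V(E)}(y,\Delta y).$$
Apply Lemma 2(a) and then 2(b) to witnesses for this limit. We obtain $B'$ with $V(B')[x]\subseteq\langle B'\rangle[y]=\{y\}$. ∎

## 4. Verification of (R)

Write $V=V(B)$ and $W=W(B)$.

### Setting (H)

Here (R) holds with $y'=y$. Since $W=\{\emptyset\}$, Proposition 3 applies to every point. This yields a relative form of the Auslander–Ellis theorem, valid in every setting.

**Lemma 4** ($\mathsf{ACA}_0^+$). *Let $S$ be $V$ or $W$, let $\xi$ be $S$-minimal, and let $x$ be a point of another system. There is $z$ such that $(\xi,z)$ is $S$-minimal and $(x,z)\to_S(z,z)$.*

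*Proof.* By Lemma 1(b), $(\xi,x)\to_S(\xi,\theta)$ for some minimal $(\xi,\theta)$. If $\theta=x$, take $z=x$. Otherwise we may take the witnesses to be nonempty and increasing, so that they form a block sequence in setting (H).

Work in that setting. Lemma 2(a,b) gives a subsequence $D$ with
$$V(D)[\xi]=\{\xi\},\qquad V(D)[(\xi,x)]\subseteq S[(\xi,\theta)].$$
Apply Proposition 3 to $D$ and $(\xi,x)$. The resulting point has the form $(\xi,z)$ and lies in $S[(\xi,\theta)]$, so it is $S$-minimal. The terms of the resulting block sequence belong to $S$ and witness $(x,z)\to_S(z,z)$. ∎

### Setting (C)

For $I\subseteq\mathsf M$, let $\Delta_Iy$ be the constant tuple in $\prod_{\sigma\in I}X_\sigma$.

**Lemma 5** ($\mathsf{ACA}_0^+$). *Suppose that $y$ is $W$-minimal, $\Delta_Iy$ is $V$-minimal, and $\sigma_a\notin I$. Then $\Delta_{I\cup\{\sigma_a\}}y$ is $V$-minimal.*

*Proof.* Apply Lemma 4 with $S=V$, with $\xi=\Delta_Iy$, and with $y$ regarded as a point of $X_{\sigma_a}$. We get $z$ such that $(\xi,z)$ is $V$-minimal. Since $\sigma_a(V)\subseteq W$, we also get $(y,z)\to_W(z,z)$ in $X\times X$.

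In particular $y\to_Wz$, so $z\to_Wy$ by $W$-minimality. Hence $(y,z)\to_W(y,y)$ in $X\times X$. Every substitution fixes every word of $W$, so the same witnesses give $(\xi,z)\to_W(\xi,y)$. By (1), $(\xi,y)$ is $V$-minimal. ∎

Now let $y$ be $V$-minimal, and let $y'$ be the canonical $W$-minimal point of $W[y]$. By (1), $y'=\Delta_{\{\mathrm{id}\}}y'$ is $V$-minimal. Add the substitutions $\sigma_a$ one at a time, using Lemma 5 and arithmetical induction. This shows that $\Delta y'$ is $V$-minimal, proving (R).

Only the *proof* that $y'$ works uses $\omega$-jumps. Its *definition* is arithmetical, as Proposition 3 requires.

### Setting (G$_k$)

Let $y_0=y$ be $V$-minimal. Starting from $y_0\to_Vy_0$, apply Lemma 1(b) successively for $j=1,\dots,k-1$, adjoining $y_{j-1}$ as a point of $X_{T^j}$. We obtain
$$(y_0,y_0,y_1,\dots,y_{k-2})\to_V(y_0,y_1,\dots,y_{k-1})\quad\text{in }\prod_{i<k}X_{T^i},$$
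where the right side is $V$-minimal. Let $(w_n)$ witness this limit, and put $y_i=y_{k-1}$ for $i\ge k$. Since $T^i$ erases every word when $i\ge k$,
$$T^i(w_n)\,y_{i-1}\to y_i\qquad\text{for every }i\ge1.$$

Put $\eta_j=(y_j,y_{j+1},\dots,y_{j+k})\in\prod_{i\le k}X_{T^i}$. The point $\eta_0$ is $V$-minimal, because the action on the last coordinate is trivial. The last display gives $T^{j+1}(w_n)\eta_j\to\eta_{j+1}$. Thus
$$\eta_0\to_W\eta_1\to_W\cdots\to_W\eta_{k-1}=\Delta y_{k-1}.$$
By (1), $\Delta y_{k-1}$ is $V$-minimal. The first coordinate gives $y\to_Wy_{k-1}$. This proves (R).

## 5. Proof of Theorem A

We work in $\mathsf{ACA}_0^+$, in setting (C) or (G$_k$). We first remove the hypothesis $W(B)[x]=\{x\}$ from Proposition 3.

**Lemma 6.** *Let $\tau\neq\mathrm{id}$, and put $S=\{\tau(w)v:w\in V(B),\ v\in W(B),\ w<v\}$. If $S[x]=\{y\}$ and $W(B)[y]=\{y\}$, then there are $E\le B$ and $z$ with $V(E)[x]=\langle E\rangle[z]=\{z\}$.*

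*Proof.* Proposition 3, applied to $y$, gives $D=(d_i)\le B$ and $z$ with $V(D)[y]=\langle D\rangle[z]=\{z\}$. Choose $i_0<j_0<i_1<j_1<\cdots$, taking $j_n$ so large that
$$usx=_nuy\quad\text{whenever }\max u\le\max d_{i_n},\ \ s\in S,\ \ \min s\ge\min d_{j_n}.$$
Let $E$ have terms $e_n=d_{i_n}\tau(d_{j_n})$.

Given $w\in V(E)$, let $e_n$ be its last unsubstituted block. Then $w=us$, where $u\in V(D)$ ends with $d_{i_n}$ and $s\in S$ begins with $\tau(d_{j_n})$. Hence $wx=_nuy$. As $\min w\to\infty$, we have $n\to\infty$ and $uy\to z$. So $V(E)[x]=\{z\}$. Finally, $\langle E\rangle[z]=\{z\}$ because $E\le D$. ∎

**Proposition 7.** *For every point $x$ there are $E$ and $z$ with $V(E)[x]=\langle E\rangle[z]=\{z\}$. They are canonical relative to the $(\omega\cdot c)$-th jump of the data, where $c=2$ in setting* (C) *and $c=k$ in setting* (G$_k$).

*Proof.* **Setting (C).** Begin with the block sequence $(\{(n,\star)\})_n$. For it, $V$ consists of all variable words and $W$ of all constant words. Lemma 4, with $\xi$ trivial, gives a $W$-minimal $y$ with $(x,y)\to_W(y,y)$. By Lemma 5, starting from $I=\emptyset$, the point $\Delta_{\mathsf M\setminus\{\mathrm{id}\}}y$ is $V$-minimal.

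Hence there are arbitrarily far variable words $w$ with every $\sigma_a(w)y$ as close to $y$ as we wish. Append to $w$ a constant word taking both $x$ and $y$ sufficiently close to $y$. This produces a block sequence satisfying the hypothesis of Lemma 2(c). The resulting subsequence satisfies the hypotheses of Lemma 6, with $\tau=\sigma_a$ for any $a$. We have used one $\omega$-jump in Lemma 4 and one in Lemma 6.

**Setting (G$_k$).** For $k=1$ we have $W(B)=\{\emptyset\}$, so Proposition 3 applies directly. For $k>1$, restrict the system to words over $\{1,\dots,k-1\}$. By induction, there are $B$ and $y$ in setting (G$_{k-1}$) with $V(B)[x]=\langle B\rangle[y]=\{y\}$.

Let $B^+$ be obtained by adding one to every letter of $B$. Then
$$W(B^+)=\langle B\rangle,\qquad T(V(B^+))\,W(B^+)\subseteq V(B).$$
So Lemma 6 applies to $B^+$ with $\tau=T$, at the cost of one more $\omega$-jump. ∎

**Corollary 8.** *Given $B_0$ and a sequence $(f_e)$ of finite colorings of words, there is $B\le B_0$ such that each $f_e$ is constant on the words of $V(B)$ with sufficiently large minimum. The complexity bound of Proposition 7 applies.*

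*Proof.* We may assume that each $f_e$ is $2$-valued. Write $B_0=(b_n)$. For $s\in\Sigma$, let $\tau_s\in\mathsf M$ send the distinguished letter ($\star$ or $k$) to $s$. Put $\iota(w)=\bigcup_{n\in\operatorname{dom}w}\tau_{w(n)}(b_n)$. The map $\iota$ commutes with products and substitutions, and sends block sequences to block sequences $\le B_0$.

Let $\mathbb F$ be the free monoid on $\mathbb N\times\Sigma$, and identify a word with the increasing list of its pairs. Make $2^{\mathbb N\times\mathbb F}$ a system by $(wx)(e,u)=x(e,u^\frown w)$. Define $x(e,u)=f_e(\iota(u))$ if $u$ is a word, and $x(e,u)=0$ otherwise. Then $(wx)(e,\emptyset)=f_e(\iota(w))$. Take $E$ from Proposition 7 and let $B=\iota(E)$. ∎

**Carlson's and Gowers' theorems.** We prove $\mathsf{CT}^d$ and $\mathsf{GT}^d_k$ below any given block sequence, by external induction on $d$. For $d=1$, apply Corollary 8 and delete finitely many blocks.

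Let $f$ color sequences of length $d+1$. Corollary 8 gives $B_1$ such that, for each $s$ of length $d$, the color $f(s^\frown w)$ has a constant value $f'(s)$ for all $w\in V(B_1)$ beyond a threshold depending on $s$. By induction, take $B_2\le B_1$ homogeneous for $f'$. Choose a subsequence $B=(b_i)$ of $B_2$ such that $b_i$ lies beyond the thresholds of the finitely many $s$ with terms in $V(b_0,\dots,b_{i-1})$. Then $B$ is homogeneous for $f$.

**The Ordered Variable Word theorem.** Fix $a\in A$. For a finite or infinite block sequence $(v_j)$, form the infinite string $\operatorname{fill}(v_0,v_1,\dots)$ by replacing $\star$ in $v_j$ with $x_j$ and writing $a$ in every unused position.

Given an instance $f$ of $\mathsf{OVW}^d$, color $(v_0,\dots,v_d)$ by the $f$-color of $\operatorname{fill}(v_0,\dots,v_d)$ cut before the first $x_d$. Let $B$ be homogeneous, by $\mathsf{CT}^{d+1}$, and put $\mathbf w=\operatorname{fill}(B)$.

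Let $u$ be an ordered $d$-variable word of length $m$. Split $[0,m)$ into consecutive intervals $I_0,\dots,I_{d-1}$, with all occurrences of $x_j$ in $I_j$. Let $v_j$ be the product over $i\in I_j$ of $b_i$ when $u(i)=x_j$, and of $\sigma_{u(i)}(b_i)$ otherwise. Let $v_d=b_m$. The cut string associated with $(v_0,\dots,v_d)$ is exactly $\mathbf w[u]$. So $\mathbf w$ is a solution.

**Variable $k$.** The construction verifying (R) in setting (G$_k$) takes $O(k)$ jumps, uniformly in $k$. Iterating it along $\mathbb N$ still takes one $\omega$-jump. So $\mathsf{ACA}_0^+$ proves Proposition 3 and Lemma 6 uniformly in $k$. For a fixed system and point, the induction in Proposition 7 is on a $\Sigma^1_1$ formula. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

We prove statement 1 in $\mathsf{ATR}_0$ by inserting Corollary 8 into Avigad's proof of the open Ramsey theorem [1].

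Let $\mathcal O$ consist of the block sequences with an initial segment in a set $O$. We may assume that the empty sequence is not in $O$. Let $\mathcal T$ be the tree of finite block sequences $s$ such that no member of $O$ has all its terms in $V(s)$. If $B$ is a path through $\mathcal T$, then no $B'\le B$ lies in $\mathcal O$, and we are done. So suppose that $\mathcal T$ is well-founded.

For $s\notin\mathcal T$, put $\ell(s)=1$ if $s\in O$, and $\ell(s)=0$ otherwise. By recursion along the Kleene–Brouwer ordering of $\mathcal T$, we define $B_s$ and $\ell(s)\in\{0,1\}$ such that:

* for every earlier $s'$, some tail of $B_s$ is $\le B_{s'}$;
* $\ell(s^\frown w)=\ell(s)$ for all $w\in V(B_s)$ with sufficiently large minimum.

At stage $s$, enumerate the earlier nodes as $s_0,s_1,\dots$. Choose a block sequence whose $i$-th term lies in $V(B_{s_j})$ for all $j\le i$; the first condition makes this possible. Below it, apply Corollary 8 to the coloring $w\mapsto\ell(s^\frown w)$, which is already defined. Each stage is canonical relative to the $(\omega\cdot c)$-th jump of the preceding construction. Replacing each node by $\omega\cdot c+1$ stages therefore gives an arithmetical transfinite recursion.

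The root is the last node. Thin $B_\emptyset$ past the thresholds, as in §5. We obtain $B$ with the following property: if $s$ has terms in $V(B)$ and all its proper initial segments lie in $\mathcal T$, then $\ell(s)=\ell(\emptyset)$.

Since $B$ is not a path through $\mathcal T$, some $t\in O$ has its terms in $V(B)$. Choose one whose last term has the least possible maximum. All proper initial segments of $t$ lie in $\mathcal T$, so $\ell(\emptyset)=\ell(t)=1$. Now let $B'\le B$. Its shortest initial segment outside $\mathcal T$ has label $1$, and hence lies in $O$. Thus $B'\in\mathcal O$, proving statement 1.

Statement 2 follows by pulling $\mathcal O$ back along the continuous map $\operatorname{fill}$. Indeed, if $\mathbf w=\operatorname{fill}(B)$, then every $\mathbf w[\mathbf u]$ equals $\operatorname{fill}(B')$ for some $B'\le B$.

For the reversals, map a block sequence to the set of minima of its terms, and an ordered $\omega$-variable word to the set of first positions of its variables. Both maps are continuous. Every infinite subset of the image of $B$, or of $\mathbf w$, is the image of some $B'\le B$, or of some $\mathbf w[\mathbf u]$. So each statement implies the open Ramsey theorem, which implies $\mathsf{ATR}_0$ over $\mathsf{RCA}_0$ [14, §V.9]. ∎

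## 7. The lower bound for Hindman's theorem

We now argue in ordinary mathematics. Let $\mathrm{FIN}$ be the set of nonempty finite subsets of $\mathbb N$, identified with the positive integers by binary expansion. If $F<G$, then $F\cup G$ corresponds to the sum. For a block sequence $D$ in $\mathrm{FIN}$, let $\mathrm{FU}(D)$ be the set of its nonempty finite unions.

An *idempotent* is an ultrafilter $p$ on $\mathrm{FIN}$ that contains each set $\{F:\min F>n\}$ and satisfies
$$\lim_{F\to p}\varphi(F)=\lim_{F\to p}\lim_{G\to p}\varphi(F\cup G)$$
for every finitely valued $\varphi$. By the Galvin–Glazer argument, every set $\mathrm{FU}(D)$ belongs to an idempotent [9].

### Coding three jumps into the limit color

**Lemma 9.** *For every $Z\le_T\emptyset'''$ there is a computable $g:\mathbb N\times\mathrm{FIN}\to\mathbb Z/2$ such that $\lim_{F\to p}g(e,F)=Z(e)$ for all $e$ and all idempotents $p$.*

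*Proof.* Everything below is uniform in $e$, which we suppress. By the limit lemma, there is a computable $\mathbb Z/2$-valued $h$ such that
$$\bar h(a,b)=\lim_th(a,b,t)\ \text{ exists},\qquad Z(e)=\lim_a\lim_b\bar h(a,b).$$
Let $m_t(a)$ be the maximum of $a$ and of all $s\in[1,t]$ such that $h(a',b',s)\ne h(a',b',s-1)$ for some $a',b'\le a$. This is computable and nondecreasing in both arguments, and $m(a)=\lim_tm_t(a)$ is finite. If $t\ge m(a)$ and $a',b'\le a$, then $m_t(a')=m(a')$ and $h(a',b',t)=\bar h(a',b')$.

We use gaps as in [2]. A *gap* of $F$ is a pair $a<b$ of consecutive elements. It is *long* if $b>m(a)$, and *apparently long in $F$* if $b>m_{\max F}(a)$. The second notion is computable, and long gaps are apparently long.

Cut $F$ at its long gaps into *pieces* $F_1<\dots<F_r$. Let $(a_i,b_i)$ be the gap between $F_i$ and $F_{i+1}$, and put $F^\flat=F_r$. If $r\ge2$, then $\max F>m(a_{r-1})$. This gives the first two of the following facts, and the third is immediate.

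* **(i)** The apparently long gaps of $F$ are $(a_1,b_1),\dots,(a_{r-1},b_{r-1})$, followed by the apparently long gaps of $F^\flat$.
* **(ii)** $h(a_i,b_i,\max F)=\bar h(a_i,b_i)$ for $i\le r-2$.
* **(iii)** If $\min G>m(\max F)$, the pieces of $F\cup G$ are those of $F$ followed by those of $G$.

Fix an idempotent $p$. For any $\varphi:\mathrm{FIN}\to\mathbb Z/2$, fact (iii) shows that the $p$-limit $\lambda$ of $\sum_i\varphi(F_i)$ satisfies $\lambda=\lambda+\lambda$. Thus
$$\lim_{F\to p}\sum_{i=1}^r\varphi(F_i)=0.\tag{2}$$
In particular, $r$ is even for $p$-almost all $F$.

*Step 1: reading the last piece.* The map $F\mapsto F^\flat$ need not be computable. Nevertheless, from a computable $c:\mathrm{FIN}\to\mathbb Z/2$ we can uniformly obtain a computable $\hat c$, independent of $p$, with
$$\lim_{F\to p}\hat c(F)=\lim_{F\to p}c(F^\flat).\tag{3}$$
Define $\hat c$ by recursion on $|F|$. If $F$ has no apparently long gap, put $\hat c(F)=0$. Otherwise cut $F$ at its first apparently long gap into $F'<F''$, and put
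$$\hat c(F)=\hat c(F')+c(F')+\hat c(F'').$$
If $r\ge2$, fact (i) gives $F'=F_1$. Induction on $r$ therefore yields
$$\hat c(F)+c(F^\flat)=\sum_{i=1}^r\bigl(\hat c(F_i)+c(F_i)\bigr).$$
Now (2) gives (3).

*Step 2: reading the boundary between two sets.* Put
$$\Phi(F)=\sum_{1\le i<r,\ i\text{ even}}\bar h(a_i,b_i).$$
If $F$ has an even number of pieces and $\min G>m(\max F)$, then
$$\Phi(F\cup G)=\Phi(F)+\bar h(\max F,\min G)+\Phi(G).$$
Take the $p$-limit in $G$ and then in $F$. The two outer terms on the right cancel, so $\lim_{F\to p}\Phi(F)=Z(e)$.

*Step 3: combining the two.* Number the apparently long gaps of $F$ from the left, starting with $1$. Let $c_0(F)$ be the sum of $h(a,b,\max F)$ over the even-numbered ones, and $c_1(F)$ the sum over the odd-numbered ones. Both functions are computable.

Suppose that $r$ is even. Every even $i<r$ is then at most $r-2$, so (ii) applies to it. By (i), the $j$-th apparently long gap of $F^\flat$ is the $(r-1+j)$-th of $F$, and this number is even exactly when $j$ is odd. Hence
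$$c_0(F)=\Phi(F)+c_1(F^\flat).$$
By (3) and Step 2, the computable function $g=c_0+\hat c_1$ has $p$-limit $Z(e)$. ∎

### Diagonalization

The next lemma is the request technique of Liao [12].

**Lemma 10.** *Suppose that $R(n,G)\in\mathrm{FIN}$ is computable, is defined for $n<\min G$, and has maximum $n$. Then there is a computable $f:\mathrm{FIN}\to2$ with $f(R(n,G)\cup G)\ne f(G)$ for all $n<\min G$.*

*Proof.* Join $G$ to $R(n,G)\cup G$ by an edge of label $n$. For $n\le\min G$, consider the vertices $E\cup G$ with $E\subseteq[0,n)$, together with their edges of label less than $n$. We claim that they form a tree.

For $n=0$ there is a single vertex. The graph for $(n+1,G)$ consists of the two disjoint graphs for $(n,G)$ and $(n,\{n\}\cup G)$, joined by one edge of label $n$. This proves the claim.

In particular, the sets with maximum $t$ form a finite tree. Color each of them by the parity of its distance from $\{t\}$. ∎

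*Proof of Theorem C.* Take $g$ from Lemma 9 for $Z=\emptyset'''$, and put $Z_G=\{i:g(i,G)=1\}$.

For an oracle $Y$, form a list $L^Y_e$ by enumerating the $e$-th $Y$-c.e. subset of $\mathrm{FIN}$. Keep an element if its maximum differs from the maxima of those already kept, and stop once $2^e$ elements have been kept. Let $L_e(G)$ be the part of $L_e^{Z_G}$ produced within $\max G$ steps.

For $n<\min G$, find the least $e\le\max G$ such that $L_e(G)$ has a member with maximum $n$, and let $R(n,G)$ be that member. If there is no such $e$, put $R(n,G)=\{n\}$. Let $f$ be given by Lemma 10, with $f(0)=0$.

Let $H$ be an infinite $\Sigma^0_4$ set; we may assume $0\notin H$. Then $H$ is the $e$-th $Z$-c.e. subset of $\mathrm{FIN}$ for some $e$. The list $L=L_e^Z$ has $2^e$ members and is produced by a finite computation.

Among any $2^j$ integers, some nonempty subset has sum divisible by $2^j$. Choosing disjoint subsets of $H\setminus L$ successively, we obtain a block sequence $D$ with $\mathrm{FU}(D)\subseteq\mathrm{FS}(H\setminus L)$. Take an idempotent $p$ containing $\mathrm{FU}(D)$. By Lemma 9, for $p$-almost all $G$ the oracle $Z_G$ agrees with $Z$ on the use of the computation of $L$. So there is $G\in\mathrm{FU}(D)$, lying beyond all members of $L$, with $\max G\ge e$ and $L_e(G)=L$.

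The lists $L_{e'}(G)$ for $e'<e$ have at most $2^e-1$ members in total. Hence some $F\in L$ satisfies $R(\max F,G)=F$. Then $f(F\cup G)\neq f(G)$, and both $F\cup G$ and $G$ belong to $\mathrm{FS}(H)$. ∎

### Full-matches

A *full-match* for a finite coloring $f$ of $\mathrm{FIN}$ consists of a finite set $\mathcal F\subseteq\mathrm{FIN}$ and a block sequence $D$ lying beyond it, such that
$$\forall G\in\mathrm{FU}(D)\ \ \exists F\in\mathcal F\quad f(F)=f(F\cup G)=f(G).$$
It is *computable* if $D$ is.

*Proof of Corollary D.* Suppose that every computable finite coloring has a computable full-match. By the isomorphism $\mathrm{FIN}\cong\mathrm{FU}(D)$, the same holds inside $\mathrm{FU}(D)$ for every computable $D$.

We run Towsner's iteration [15] on the coloring $f_0=f$ of Theorem C. Choose a computable full-match $(\mathcal F_n,D_n)$ for $f_n$, inside $\mathrm{FU}(D_{n-1})$ if $n>0$. For $G\in\mathrm{FU}(D_n)$ put $f_{n+1}(G)=(f_n(G),F)$, where $F\in\mathcal F_n$ is the least witness for $G$. Being an index of a computable full-match is a $\Pi^0_2$ property, so $\emptyset''$ computes such a sequence $(\mathcal F_n)$.

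For each $n$ there are $F_i\in\mathcal F_i$ $(i\le n)$ with $\mathrm{FU}(F_0,\dots,F_n)$ monochromatic for $f$. To see this, start with any $F_n\in\mathcal F_n$ and work downwards. If $f_{i+1}$ has constant value $(c,F_i)$ on $\mathrm{FU}(F_{i+1},\dots,F_n)$, then $f_i$ has constant value $c$ on $\mathrm{FU}(F_i,\dots,F_n)$.

These finite sequences form an infinite tree that is $\emptyset''$-computable and $\emptyset''$-computably bounded. It has a $\emptyset'''$-computable path. That path is a $\Delta^0_4$ solution for $f$, contradicting Theorem C. ∎
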